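\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\H{\mathcal H}
\def\E{\mathcal E}
\def\K{\mathcal K}
\DeclareMathOperator{\dv}{div}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[The factorisation conjecture of Wu]{A proof of the factorisation conjecture of Wu for the Hardy space $\H^1(\R^n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wu conjectured in 1996 that every function in the real Hardy space $\H^1(\R^n)$ equals $\omega\gamma-\sum_j R_j\omega R_j\gamma$ for a single pair $\omega,\gamma\in L^2(\R^n)$, where $R_j$ are the Riesz transforms. We prove the conjecture in all dimensions. This extends the Riesz factorisation $H^1=H^2\cdot H^2$ to $\R^n$ and answers the surjectivity question of Coifman, Lions, Meyer and Semmes positively for Wu's operator. We also show that surjectivity survives all small weakly continuous perturbations, that $L^p$ data can be factorised with dimension-free bounds, and that one cannot take $\omega=\gamma$.
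\end{abstract}

\maketitle

\section{Introduction}
Throughout the paper, functions are real-valued. Fix $0\le\chi\in C_c^\infty(B(0,1))$ with $\int\chi=1$ and $\chi(0)>0$, and put $\chi_t=t^{-n}\chi(\cdot/t)$. The Hardy space $\H^1(\R^n)$ consists of those $f\in L^1(\R^n)$ for which
\[\norm{f}_{\H^1}:=\Big\lVert\sup_{t>0}|\chi_t*f|\Big\rVert_{L^1}<\infty.\]

Coifman, Lions, Meyer and Semmes discovered that Jacobians and many other weakly continuous nonlinear quantities take values in $\H^1(\R^n)$, and they asked whether these quantities are \emph{onto}~\cite{CLMS93}. For the Jacobian, Suragan has recently given a negative answer~\cite{Sur26}, which also disproves a conjecture of Iwaniec~\cite{Iwa97}. For $n\ge2$, the published positive results known to us are \emph{weak} factorisations, in which $f$ is an infinite sum of values of the operator~\cite{CLMS93,CRW76,Hyt21}.

On the line, one term suffices. By a theorem of F.~Riesz, an analytic $H^1$ function is a product of two $H^2$ functions. Taking real parts, every $f\in\H^1(\R)$ equals $\omega\gamma-H\omega H\gamma$, where $H$ is the Hilbert transform and $\omega,\gamma\in L^2(\R)$. In $\R^n$ the role of $\omega+iH\omega$ passes to the Stein--Weiss system $(\omega,R\omega)$, where $R=(R_1,\dots,R_n)$. The scalar part of the Clifford product of two such systems is
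\[\tilde Q(\omega,\gamma):=\omega\gamma-R\omega\cdot R\gamma.\]
We denote $Q\omega:=\tilde Q(\omega,\omega)=\omega^2-|R\omega|^2$. The following conjecture of Wu~\cite[p.~237]{Wu96} is recorded in this form by Lindberg in~\cite[Example 3.7]{Lin22}.

\begin{conjecture}\label{c:Wu}
$\H^1(\R^n)=\{\tilde Q(\omega,\gamma)\colon\omega,\gamma\in L^2(\R^n)\}$.
\end{conjecture}

We prove Conjecture \ref{c:Wu}. The classical argument uses Blaschke products and analytic square roots, and neither is available when $n\ge2$.

\subsection{Connection to commutators}
For $b\in\mathrm{BMO}(\R^n)$, the operator $T_b:=\sum_j[R_j,b]R_j$ satisfies $\av{T_b\omega,\gamma}=\av{b,\tilde Q(\omega,\gamma)}$. It is bounded on $L^2$~\cite{CRW76}, and it is compact when $b$ lies in $\mathrm{CMO}(\R^n)$, the predual of $\H^1(\R^n)$~\cite{Uch78}. Thus $2\tilde Q$ is the quadratic map generated by $\tilde T_b(\omega,\gamma):=(T_b\gamma,T_b\omega)$.

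Lindberg axiomatised such families of operators and asked under which assumptions the quadratic map is surjective~\cite[Question 1.5]{Lin22}. He also pointed out that the linearisation at a point is never onto, since $\H^1$ is not isomorphic to a Hilbert space. This rules out a direct use of the implicit function theorem.

\subsection{Overall strategy and aim}
Since
\begin{equation}\label{e:polar}
Q\omega_1-Q\omega_2=\tilde Q(\omega_1+\omega_2,\omega_1-\omega_2),
\end{equation}
we aim to solve $Q\omega_1-Q\omega_2=f$. We look for \emph{non-negative} $\omega_1,\omega_2$, which take the place of outer functions, and we first work on a large torus.

\vspace{0.2cm}
$\bullet$ For $f\ge0$, the equation $Q\omega=f$ reads $\omega=(|R\omega|^2+f)^{1/2}$. The right hand side is non-expansive in $L^2$, much as in the theory of the Beltrami equation~\cite{AIM09}.

$\bullet$ The parts $f^\pm$ of $f\in\H^1$ have no cancellation, so they cannot be treated separately. We subtract the same term from both and solve
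\begin{equation}\label{e:model}
Q\omega_1=f^+-\omega_1\omega_2,\qquad Q\omega_2=f^--\omega_1\omega_2.
\end{equation}
Integration gives $\int\omega_1\omega_2\le\norm f_{L^1}$.

$\bullet$ An entropy inequality, essentially $\int w^2\le\int Qw\log w$, reverses the estimate $\norm{Qw}_{\H^1}\lesssim\norm w_{L^2}^2$ on the cone $|Rw|\le2w$. It therefore suffices to bound $Q\omega_i$ in $\H^1$.

$\bullet$ The averages of $Q\omega_1$ and $Q\omega_2$ differ by an average of $f$. At each point and scale, both are thus controlled by $f$ and the \emph{smaller} of $\omega_1,\omega_2$. An $A_\infty$ estimate bounds the smaller one by means of $\omega_1\omega_2$, and this closes the argument.

\subsection{Main results}
\begin{theorem}\label{t:main}
Let $n\ge1$. For every $f\in\H^1(\R^n)$ there exist $\omega,\gamma\in L^2(\R^n)$ such that
\[f=\omega\gamma-\sum_{j=1}^nR_j\omega R_j\gamma,\qquad|\gamma|\le\omega,\qquad\norm\omega_{L^2}^2\le C_n\norm f_{\H^1}.\]
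In particular, Conjecture \ref{c:Wu} is true.
\end{theorem}

Theorem \ref{t:main} is the case $G=0$ of the following result, which is proved in \textsection\ref{s:main}.

\begin{theorem}\label{t:stable}
There exists $\epsilon_n>0$ with the following property. Suppose $G\colon L^2(\R^n)^2\to\H^1(\R^n)$ is weak-to-weak$^*$ sequentially continuous and
\[\norm{G(\omega,\gamma)}_{\H^1}\le\epsilon_n(\norm\omega_{L^2}^2+\norm\gamma_{L^2}^2).\]
Then for every $f\in\H^1(\R^n)$, the equation $\tilde Q(\omega,\gamma)+G(\omega,\gamma)=f$ has a solution with $|\gamma|\le\omega$ and $\norm\omega_{L^2}^2\le C_n\norm f_{\H^1}$.
\end{theorem}

In every dimension, this produces an open set of surjective operators in the framework of~\cite{Lin22}.

\begin{corollary}
Let $b\mapsto S_b$ be a linear map from $\mathrm{CMO}(\R^n)$ into the compact operators on $L^2(\R^n)^2$. If $\norm{S_b-\tilde T_b}\le\epsilon_n'\norm b_{\mathrm{BMO}}$ for a small enough $\epsilon_n'>0$, then the map $Q_S$ defined by $\av{b,Q_Sz}:=\av{S_bz,z}$ is onto $\H^1(\R^n)$.
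\end{corollary}

Indeed, Theorem \ref{t:stable} applies to $G=Q_S/2-\tilde Q$. For $L^p$ data we obtain constants that do not depend on $n$.

\begin{theorem}\label{t:Lp}
Let $1<p<\infty$, $p'=p/(p-1)$ and $f\in L^p(\R^n)$.
\begin{enumerate}
\item[(i)] If $f\ge0$, then $f=Q\omega$ for some $\omega\ge0$ with $\norm\omega_{L^{2p}}^2\le\frac12pp'\norm f_{L^p}$.
\item[(ii)] In general, $f=\tilde Q(\omega,\gamma)$ with $|\gamma|\le\omega$ and $\norm\omega_{L^{2p}}^2\le2pp'\norm f_{L^p}$.
\end{enumerate}
\end{theorem}

Finally, two different factors are needed in Theorem \ref{t:main}. For $n=1$ this is classical; see~\cite[Appendix A]{Lin22}.

\begin{theorem}\label{t:square}
For $n\ge2$, the map $Q\colon L^2(\R^n)\to\H^1(\R^n)$ is not surjective.
\end{theorem}

We do not obtain a continuous right inverse of $\tilde Q$, and we do not characterise all surjective quadratic quantities.

\section{Preliminaries}
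We write $\T_L=\R^n/L\mathbb Z^n$ and $\T=\T_1$, and we regard functions on $\T_L$ as periodic functions on $\R^n$. The average of $u$ over a set $I$ is $\av u_I$, and $\bar u:=\av u_\T$. The Hardy--Littlewood maximal operator is $M$. Constants in $\lesssim$ depend only on $n$ and $\chi$.

Let $\Lambda=(-\Delta)^{1/2}$ and $R=-\nabla\Lambda^{-1}$, with $R1=0$ on $\T_L$. By Parseval's identity,
\begin{equation}\label{e:mean}
\int_\T Q\omega=\bar\omega^2.
\end{equation}
By interpolation, the norm of $R\colon L^r(\T)\to L^r(\T,\R^n)$ tends to $1$ as $r\to2$.

\subsection{Hardy spaces and weights}
We set $\norm f_{\H^1(\T_L)}:=\norm{\sup_{t>0}|\chi_t*f|}_{L^1(\T_L)}$. This norm dominates the $L^1$ norm, and periodisation is a contraction from $\H^1(\R^n)$ to $\H^1(\T_L)$. We use the following standard facts.

\begin{enumerate}
\item[(F1)] If $f\in L^r(\T)$ for some $r>1$ and $b\in\mathrm{BMO}(\T)$, then $|\int_\T fb|\lesssim\norm f_{\H^1(\T)}(\norm b_{\mathrm{BMO}}+|\bar b|)$~\cite{FS72,Gol79}.
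\item[(F2)] Let $f$ be supported in a cube $I$ and have mean zero. Then $\norm f_{\H^1}\lesssim|I|\av{|f|^{4/3}}_I^{3/4}$. Moreover, $f\in\H^1(\R^n)$ whenever $f\in L\log L$~\cite[Chapter III]{Ste93}.
\item[(F3)] If a doubling weight $u$ satisfies $\av{u^r}_B^{1/r}\le C\av u_B$ on all balls for some $r>1$, then $\av u_B\le C'\exp\av{\log u}_B$ on all balls. Here $C'$ depends only on $n,r,C$ and the doubling constant~\cite[\textsection7.3]{Gra14}.
\item[(F4)] There is an orthonormal basis $\psi_1,\psi_2,\ldots\in C_c^1(\R^n)$ of $L^2(\R^n)$ such that the projections $\Pi_kf=\sum_{j\le k}\av{f,\psi_j}\psi_j$ satisfy $\norm{\Pi_kf}_{\H^1}\le C_1\norm f_{\H^1}$ and $\Pi_kf\to f$ in $\H^1$ for all $f\in\H^1(\R^n)$~\cite[Chapters 3 and 5]{Mey92}.
\end{enumerate}

\subsection{Conjugate harmonic systems}
Let $\omega\in L^q(\R^n)$ or $\omega\in L^q(\T_L)$, where $2\le q<\infty$. We always write $\Omega=(\omega,R\omega)$, and similarly $\Gamma=(\gamma,R\gamma)$. Let $P_t$ be convolution with the Poisson kernel $P_t(x)=c_nt(t^2+|x|^2)^{-(n+1)/2}$. The harmonic functions $w=P_t\omega$ and $X=P_tR\omega$ satisfy
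\begin{equation}\label{e:CR}
\partial_tw+\dv_xX=0,\qquad\partial_tX=\nabla_xw,\qquad\partial_jX_k=\partial_kX_j.
\end{equation}
By a theorem of Stein and Weiss~\cite{SW60}, $|P_t\Omega|^s$ is subharmonic for every positive $s\ge(n-1)/n$.

The equations \eqref{e:CR} imply Rellich's identity $\partial_t(w^2-|X|^2)=-2\dv_x(wX)$. Since $P_t\Omega\to\Omega$ in $L^2_{loc}$ as $t\to0$, we get, for $\Phi\in C^1_c(\R^{n+1})$,
\begin{equation}\label{e:flux}
\int_{\R^n}\Phi(\cdot,0)\,Q\omega=-\int_0^\infty\!\!\int_{\R^n}\big[(w^2-|X|^2)\partial_t\Phi+2wX\cdot\nabla_x\Phi\big]\,dx\,dt.
\end{equation}
We need a pointwise form of the $\H^1$ bound on $\tilde Q$, in the spirit of~\cite{CLMS93}. For the use of harmonic extensions in such estimates see~\cite{LS20}. We fix $\theta:=1/(2n)$.

\begin{lemma}\label{l:upper}
For $\omega,\gamma\in L^2(\R^n)$ or $L^2(\T)$, and for all $x$ and $t>0$,
\begin{align}
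|\chi_t*\tilde Q(\omega,\gamma)(x)|&\lesssim t^{-n-1}\int_0^t\!\!\int_{B(x,t)}|P_s\Omega||P_s\Gamma|\,dy\,ds\label{e:box}\\
&\lesssim(P_t|\Omega|(x))^\theta\,M\big[(M\Omega)^{1-\theta}M\Gamma\big](x).\label{e:pointwise}
\end{align}
Consequently, $\norm{\tilde Q(\omega,\gamma)}_{\H^1}\lesssim\norm\omega_{L^2}\norm\gamma_{L^2}$.
\end{lemma}

\begin{proof}
For \eqref{e:box}, polarise \eqref{e:flux} and take $\Phi(y,s)=\chi_t(x-y)\zeta(s/t)$ with $\zeta\in C_c^\infty(-1,1)$, $\zeta(0)=1$. If $s\le t$ and $|y-x|\le t$, then $P_s(y-\cdot)\lesssim(t/s)^nP_t(x-\cdot)$. Also $|P_s\Omega|\lesssim M\Omega$, and so
\[|P_s\Omega(y)|\lesssim(t/s)^{1/2}(P_t|\Omega|(x))^\theta(M\Omega(y))^{1-\theta}.\]
This gives \eqref{e:pointwise}. The last claim follows from H\"older's inequality and the boundedness of $M$ on $L^2$ and $L^{2/(2-\theta)}$.
\end{proof}

The next lemma takes us from large tori to $\R^n$.

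\begin{lemma}\label{l:limit}
Let $2\le q<\infty$, $L_k\to\infty$, $I_k=(-L_k/2,L_k/2)^n$ and $\omega_k\in L^q(\T_{L_k})$. If $1_{I_k}\omega_k\rightharpoonup\omega$ in $L^q(\R^n)$, then $\int\varphi\,Q\omega_k\to\int\varphi\,Q\omega$ for all $\varphi\in C_c^1(\R^n)$. Here $Q\omega_k$ is formed with the periodic Riesz transforms.
\end{lemma}

\begin{proof}
By scaling, the norm of $R$ on $L^q(\T_L)$ does not depend on $L$. Arguing along subsequences, we may thus assume that $1_{I_k}R\omega_k\rightharpoonup X$ in $L^q$. For $|x|\le L_k/4$, the complement of $I_k$ contributes $O(tL_k^{-n-1}\norm{\Omega_k}_{L^1(I_k)})=O(t/L_k)$ to $P_t\Omega_k(x)$. Hence $P_t\Omega_k\to P_t(\omega,X)$ locally uniformly in $\{t>0\}$, and the limit satisfies \eqref{e:CR}. It follows that $P_t(X-R\omega)$ is independent of $t$. Letting $t\to\infty$ gives $X=R\omega$.

On a fixed ball, the $L^2$ norms of $P_t\Omega_k$ are bounded uniformly in $t$ and large $k$. We may therefore pass to the limit in \eqref{e:flux} by dominated convergence in $t$.
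\end{proof}

\section{Lower bounds for $Q$ on non-negative functions}

\subsection{An entropy inequality}
We apply Green's formula to a function of the harmonic extension, as in P.~Stein's proof of the conjugate function theorem~\cite{Ste33}. When $n\ge2$, the Laplacian of this function contains a term of the wrong sign. We remove it by adding a horizontal divergence.

\begin{proposition}\label{p:entropy}
Let $g$ and $\ell\ge0$ be smooth on $(0,\infty)$, with $2sg'(s)=2\ell(s)+s\ell'(s)$. Let $0<w\in C^\infty(\T)$, and denote the harmonic extension of $(w,Rw)$ by $(w,X)$. Then
\begin{multline*}
\int_\T g(w)\,Qw\ge\bar w^2g(\bar w)\\
+\int_0^\infty\!\!\int_\T t\Big[(2s\ell)'(w)+\frac12\Big(1-\frac{|X|^2}{w^2}\Big)(s^2\ell')'(w)\Big]|\nabla_{x,t}w|^2\,dx\,dt.
\end{multline*}
In particular,
\begin{equation}\label{e:entropy}
\int_\T w^2\le\bar w^2+\int_\T Qw\,\log\frac w{\bar w}.
\end{equation}
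\end{proposition}

\begin{proof}
As $t\to\infty$, the pair $(w,X)$ tends to $(\bar w,0)$ and its derivatives decay exponentially. Hence, for $F$ smooth on $(0,\infty)\times\R^n$,
\begin{equation}\label{e:Green}
\int_\T F(w,Rw)=F(\bar w,0)+\int_0^\infty\!\!\int_\T t\,\Delta_{x,t}[F(w,X)]\,dx\,dt.
\end{equation}
Denote $a=\partial_tw$, $v=\nabla_xw=\partial_tX$ and $A=\nabla_xX$. By \eqref{e:CR}, $A$ is symmetric with trace $-a$. Writing $|A|$ for the Hilbert--Schmidt norm, put
\[D=a^2+|v|^2,\qquad Y=v\cdot(AX+aX),\qquad Z=|A|^2-a^2.\]
Then $\nabla_{x,t}w\cdot\nabla_{x,t}|X|^2=2Y$ and $\Delta_{x,t}|X|^2=2(D+Z)$. With $g,\ell$ and their derivatives evaluated at $w$, we get
\[\Delta_{x,t}\big[g\,(w^2-|X|^2)\big]=\big[4wg'+(w^2-|X|^2)g''\big]D-4g'Y-2gZ.\]
Since $\sum_j\partial_jA_{jk}=-\partial_ka$, we have $\dv_x(AX+aX)=Z$. Therefore
\[\dv_x\big[(2g+\ell)(AX+aX)\big]=(2g+\ell)Z+(2g'+\ell')Y,\]
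and this expression integrates to zero over $\T$. As $2g'-\ell'=2\ell/w$, the sum of the last two displays is
\begin{equation}\label{e:sum}
\big[4wg'+(w^2-|X|^2)g''\big]D-\ell\,(2Y/w-Z).
\end{equation}
With $\xi=X/w$,
\[2Y/w-Z=2v\cdot A\xi-|A|^2+2a\,v\cdot\xi+a^2\le(|v||\xi|+|a|)^2\le(1+|\xi|^2)D.\]
Thus \eqref{e:sum} is at least $[4wg'-2\ell+(1-|\xi|^2)(w^2g''+\ell)]D$. The relation between $g$ and $\ell$ gives $4sg'-2\ell=(2s\ell)'$ and $s^2g''+\ell=\frac12(s^2\ell')'$. The first claim now follows from \eqref{e:Green}.

For \eqref{e:entropy}, take $\ell=1$ and $g(s)=\log(s/\bar w)$, and use \eqref{e:Green} with $F=w^2$.
\end{proof}

\subsection{The lower bound in $\H^1$}
On the line, the condition $|Hw|\le Cw$ is familiar from the Helson--Szeg\H o theorem~\cite{HS60}. We use its analogue for the Riesz transforms.

\begin{proposition}\label{p:reverse}
Suppose $w\in L^r(\T)$ for some $r>2$, $w\ge1$ and $|Rw|\le2w$. Then
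\begin{equation}\label{e:Jensen}
P_tw(x)\lesssim\exp\av{\log w}_{B(x,t)}\qquad\text{for all $x$ and $t>0$,}
\end{equation}
and $\norm w_{L^2}^2\lesssim\norm{Qw}_{\H^1(\T)}$.
\end{proposition}

\begin{proof}
Let $s=n/(n+1)$ and $W=(w,Rw)$. The function $|P_tW|^s$ is subharmonic, and it is bounded for $t\ge\tau>0$. Thus $|P_{t+\tau}W|^s\le P_t(|P_\tau W|^s)$. Letting $\tau\to0$ gives
\[(P_tw)^s\le3P_t(w^s).\]
By H\"older's inequality, the set $|y-x|\ge Nt$ contributes at most $(C/N)^{1-s}(P_tw(x))^s$ to $P_t(w^s)(x)$. For a large $N=N(n)$ this can be absorbed, so that $(P_tw(x))^s\lesssim\av{w^s}_{B(x,Nt)}$. The kernels satisfy $P_{Nt}\le NP_t$. After replacing $Nt$ by $t$ we obtain
\[\av w_{B(x,2t)}\lesssim P_tw(x)\lesssim\av{w^s}_{B(x,t)}^{1/s}.\]
Hence $w^s$ is doubling and satisfies a reverse H\"older inequality with exponent $1/s$. Now (F3) gives \eqref{e:Jensen}.

Let $b=\log(w/\bar w)$. By \eqref{e:Jensen}, $\av{\exp(b-\av b_B)}_B\lesssim1$ for all balls $B$. Thus $\av{|b-\av b_B|}_B=2\av{(b-\av b_B)^+}_B\lesssim1$. Letting $t\to\infty$ in \eqref{e:Jensen} and using Jensen's inequality, we also get $|\bar b|\lesssim1$.

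We apply \eqref{e:entropy} to $P_\tau w$ and let $\tau\to0$. This is legitimate since $QP_\tau w\to Qw$ in $L^{r/2}$ and $\log P_\tau w\to\log w$ in every $L^q$, $q<\infty$. By \eqref{e:mean} and (F1),
\[\norm w_{L^2}^2\le\int_\T(1+b)\,Qw\lesssim\norm{Qw}_{\H^1(\T)}.\qedhere\]
\end{proof}

\subsection{The lower bound in $L^p$}
\begin{proposition}\label{p:Lq}
Let $2<q<\infty$ and $0\le\kappa\le1/q$. Suppose $0\le w\in L^r(\T)$ for some $r>2$, and
\[|Rw|^2\le(1+\kappa)w^2,\qquad Qw\le K(1+w).\]
Then $\norm w_{L^q}\le C(q,K)$ and
\begin{equation}\label{e:Lq}
\Big(1-\frac{\kappa q}4\Big)\norm w_{L^q}^2\le\frac{q^2}{4(q-2)}\norm{(Qw)^+}_{L^{q/2}}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume $w\not\equiv0$. Put $m=q-2$ and $c=1-\kappa q/4\ge3/4$. For $0<\epsilon\le1$ define $y=(1+\epsilon s)^{-1}$ and
\[\ell(s)=(sy)^m,\qquad g(s)=\frac{\ell(s)}2+\int_0^s\ell(\sigma)\frac{d\sigma}\sigma,\qquad\Psi(s)=\int_0^s2\sigma\ell(\sigma)\,d\sigma.\]
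Then $2sg'=2\ell+s\ell'$, and
\[\Psi''=(2s\ell)'=2(1+my)\ell,\qquad0\le(s^2\ell')'=m(m+1)y^2\ell\le\tfrac m2\Psi''.\]
Since $\ell(s)/s^m$ decreases, $\Psi\ge\frac2qs^2\ell$. Since $(s^2g)'\ge2s\ell$, we have $\Psi\le s^2g$.

The inequality $|Rw|\le\sqrt{1+\kappa}\,w$ passes to harmonic extensions. When Proposition \ref{p:entropy} is applied to $P_\tau w$, the bracket is therefore at least $c\Psi''$. We use \eqref{e:Green} with $F=\Psi$ and let $\tau\to0$. This is allowed because $r>2$, $\ell$ is bounded and $g$ grows logarithmically. The result is
\begin{equation}\label{e:truncated}
\frac{2c}q\int_\T w^2\ell(w)\le c\int_\T\Psi(w)\le\int_\T g(w)\,Qw.
\end{equation}

We have $0\le g(s)\le1/m+\ell(s)(1+\log^+s)$ and $\ell(s)\le s^m$, while $\ell(s)\ge2^{-m}$ for $s\ge1$. Consequently,
\[K(1+s)g(s)\le q^{-1}s^2\ell(s)+C(q,K)\]
uniformly in $\epsilon$. Absorbing in \eqref{e:truncated} and letting $\epsilon\to0$ gives the first claim. For \eqref{e:Lq}, insert $g(s)\le\frac q{2m}s^m$ in \eqref{e:truncated}, let $\epsilon\to0$ and use H\"older's inequality.
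\end{proof}

\section{The proof of Theorems \ref{t:main} and \ref{t:stable}}\label{s:main}

\subsection{A damped equation}
\begin{lemma}\label{l:damped}
Let $0<\kappa\le1/4$, and let $\sigma,h\in L^\infty(\T)$ take values in $[0,K]$. The equation
\[Q\omega+\sigma\omega+\kappa\omega^2=h\]
has a unique non-negative solution $\omega\in L^2(\T)$. It depends continuously on $(\sigma,h)\in L^\infty\times L^\infty$, and $\norm\omega_{L^4}\le C(K)$ with $C(K)$ independent of $\kappa$.
\end{lemma}

\begin{proof}
For $\omega\ge0$ the equation is equivalent to
\[\omega=\frac{-\sigma+\sqrt{\sigma^2+4(1+\kappa)(|R\omega|^2+h)}}{2(1+\kappa)}.\]
The right hand side is $(1+\kappa)^{-1/2}$-Lipschitz in $R\omega$, and it is $1$-Lipschitz in each of $\sigma$ and $\sqrt h$. It thus defines a contraction on $L^2(\T)$, and also on $L^r(\T)$ for $r>2$ close to $2$. This gives existence, uniqueness, continuous dependence and $\omega\in L^r$.

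The function $w=\omega+K$ satisfies $|Rw|^2\le(1+\kappa)\omega^2+K\omega\le(1+\kappa)w^2$ and $Qw\le K+2Kw$. Proposition \ref{p:Lq} with $q=4$ gives the $L^4$ bound.
\end{proof}

\subsection{The coupled system}
The following proposition is the core of the proof. The datum is allowed to depend on the solution in order to accommodate $G$.

\begin{proposition}\label{p:core}
There exists $C_0=C_0(n)$ with the following property. Let $\K\subset C(\T_L)$ be a non-empty compact convex set with $\norm h_{\H^1(\T_L)}\le1$ for all $h\in\K$. Let $F\colon L^2(\T_L)^2\to\K$ be continuous, and let $\eta>0$. Then there exist $\omega_1,\omega_2\ge0$ such that $\norm{\omega_1}_{L^2}^2+\norm{\omega_2}_{L^2}^2\le C_0$ and
\begin{equation}\label{e:approx}
\Big|\int_{\T_L}\varphi\,\big(Q\omega_1-Q\omega_2-F(\omega_1,\omega_2)\big)\Big|\le\eta\norm\varphi_{C^1}\qquad\text{for all }\varphi\in C^1(\T_L).
\end{equation}
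\end{proposition}

The scalings $\omega\mapsto L^{n/2}\omega(L\cdot)$ and $h\mapsto L^nh(L\cdot)$ preserve the $L^2$ and $\H^1$ norms, so we assume $L=1$. We choose two parameters, in the following order.

First, take a small $\delta>0$ with $1/\delta\in\mathbb N$ such that $|h(x)-h(y)|\le1$ whenever $h\in\K$ and $|x-y|\le\delta$. Divide $\T$ into cubes $I$ of side $\delta$, and put
\[Eu=\sum_I\av u_I1_I,\qquad\Sigma=\{\sigma\ge0\colon E\sigma=\sigma,\ \bar\sigma\le1\}.\]
Second, note that $\Sigma$ and $\K$ are bounded in $L^\infty$. We may thus take $\kappa\in(0,1/4]$ so small that all the solutions of Lemma \ref{l:damped} with data $(\sigma,h^\pm)$, $\sigma\in\Sigma$, $h\in\K$, satisfy
\begin{equation}\label{e:kappa}
\kappa\norm\omega_{L^4}^2\le\delta.
\end{equation}
We begin by solving a regularised version of \eqref{e:model}.

\begin{claim}
There exist $\omega_1,\omega_2\ge0$ satisfying \eqref{e:kappa} such that, with $h=F(\omega_1,\omega_2)$, $\Theta_1=\omega_1E\omega_2$ and $\Theta_2=\omega_2E\omega_1$,
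\begin{equation}\label{e:system}
Q\omega_1=h^+-\Theta_1-\kappa\omega_1^2,\qquad Q\omega_2=h^--\Theta_2-\kappa\omega_2^2.
\end{equation}
Moreover, $\int_\T\Theta_i\le1$, and \eqref{e:approx} holds if $\delta$ is small enough.
\end{claim}

\begin{proof}
Given $(\sigma_1,\sigma_2,h)\in\Sigma\times\Sigma\times\K$, let $\omega_1$ and $\omega_2$ be the solutions of Lemma \ref{l:damped} with data $(\sigma_1,h^+)$ and $(\sigma_2,h^-)$. By \eqref{e:mean},
\[\bar\omega_i^2+\int_\T\sigma_i\omega_i\le\norm h_{L^1}\le1.\]
Hence $(\sigma_1,\sigma_2,h)\mapsto(E\omega_2,E\omega_1,F(\omega_1,\omega_2))$ is a continuous self-map of a compact convex set. Schauder's theorem gives a fixed point, and so \eqref{e:system} holds with $\int\Theta_i\le1$.

On each cube $I$, both $\Theta_1$ and $\Theta_2$ have average $\av{\omega_1}_I\av{\omega_2}_I$. Therefore $|\int\varphi(\Theta_1-\Theta_2)|\lesssim\delta\norm{\nabla\varphi}_{L^\infty}$. Together with \eqref{e:kappa}, this gives \eqref{e:approx}.
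\end{proof}

It remains to prove that the finite quantity
\[\E:=1+\norm{\omega_1}_{L^2}^2+\norm{\omega_2}_{L^2}^2\]
satisfies $\E\lesssim1$. We first move $\omega_1$ and $\omega_2$ into the cone of Proposition \ref{p:reverse} by the iteration of Rubio de Francia~\cite{RdF84}.

\begin{claim}\label{cl:majorant}
There exist $w_1,w_2$ satisfying the hypotheses of Proposition \ref{p:reverse} such that
\begin{equation}\label{e:w}
|\Omega_i|\le3w_i,\qquad\norm{w_i}_{L^2}^2\lesssim\E,\qquad\int_\T Ew_1\,Ew_2\lesssim\E^{1/2}.
\end{equation}
Furthermore, $\E\lesssim\E^{1/2}+\norm{Q\omega_1}_{\H^1}+\norm{Q\omega_2}_{\H^1}$.
\end{claim}

\begin{proof}
Define
\[\rho_0=1+\Theta_1^{1/2}+\Theta_2^{1/2},\qquad\rho_{k+1}=|R\rho_k|,\qquad\rho=\sum_{k\ge0}2^{-k}\rho_k.\]
Since $\rho_0\in L^4$, the series converges in $L^r$ for $r>2$ close to $2$. We have $\norm\rho_{L^2}\le6$ and $|R\rho|\le2(\rho-\rho_0)$. By \eqref{e:system}, $|R\omega_i|^2\le(1+\kappa)\omega_i^2+\Theta_i$, so that $|R\omega_i|\le2\omega_i+\rho_0$.

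Thus $w_i:=\omega_i+\rho\ge1$ satisfies $|Rw_i|\le2w_i$ and the first two bounds of \eqref{e:w}. For the third,
\[\int Ew_1\,Ew_2=\int w_1Ew_2=\int\Theta_1+\int\omega_1E\rho+\int\rho\,Ew_2\lesssim\E^{1/2}.\]
Finally, $Qw_i=Q\omega_i+\tilde Q(\rho,2\omega_i+\rho)$. Proposition \ref{p:reverse} and Lemma \ref{l:upper} give
\[\norm{\omega_i}_{L^2}^2\le\norm{w_i}_{L^2}^2\lesssim\norm{Q\omega_i}_{\H^1}+\E^{1/2}.\qedhere\]
\end{proof}

\begin{claim}\label{cl:small}
For $i=1,2$,
\[\norm{Q\omega_1-Q\omega_2}_{\H^1}+\Big\lVert\sup_{t\le\delta}|\chi_t*Q\omega_i|\Big\rVert_{L^1}\lesssim\E^{1/2}.\]
\end{claim}

\begin{proof}
We estimate the terms of \eqref{e:system} one at a time. We have $\norm h_{\H^1}\le1$, and $\chi_t*h^\pm\le|h|+1$ for $t\le\delta$. By \eqref{e:kappa}, $\norm{\kappa\omega_i^2}_{\H^1}\lesssim\norm{\kappa\omega_i^2}_{L^2}\le1$.

On each cube $I$ we have $\av{\Theta_i^2}_I^{1/2}\le\av{\omega_1^2+\omega_2^2}_I$. By the inequalities of H\"older and Cauchy--Schwarz,
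\begin{equation}\label{e:atoms}
\sum_I|I|\av{\Theta_i^{4/3}}_I^{3/4}\le\sum_I|I|\av{\Theta_i}_I^{1/2}\av{\omega_1^2+\omega_2^2}_I^{1/2}\le\E^{1/2}.
\end{equation}
Since $(\Theta_1-\Theta_2)1_I$ has mean zero, (F2) and \eqref{e:atoms} give $\norm{\Theta_1-\Theta_2}_{\H^1}\lesssim\E^{1/2}$.

The function $\sup_{t\le\delta}\chi_t*(\Theta_i1_I)$ is supported in $3I$. By the maximal theorem in $L^{4/3}$, its integral is $\lesssim|I|\av{\Theta_i^{4/3}}_I^{3/4}$. Summing with \eqref{e:atoms} completes the proof.
\end{proof}

\begin{claim}\label{cl:large}
We have $\big\lVert\sup_{t>\delta}\min_{i=1,2}|\chi_t*Q\omega_i|\big\rVert_{L^1}\lesssim\E^{1-\theta/4}$.
\end{claim}

\begin{proof}
Let $u=(Ew_1\,Ew_2)^{1/2}$, so that $\norm u_{L^2}\lesssim\E^{1/4}$ by \eqref{e:w}. Note that $E[(w_1w_2)^{1/2}]\le u$. When $t>\delta$, every cube $I$ that meets $B(x,t)$ lies in $B(x,(1+\sqrt n)t)$. Using \eqref{e:Jensen} for $w_1$ and $w_2$ and then Jensen's inequality, we get
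\[\min_iP_tw_i(x)\le\big(P_tw_1(x)P_tw_2(x)\big)^{1/2}\lesssim\av{(w_1w_2)^{1/2}}_{B(x,t)}\lesssim Mu(x).\]
Since $|\Omega_i|\le3w_i$, the estimate \eqref{e:pointwise} yields
\[\sup_{t>\delta}\min_i|\chi_t*Q\omega_i|\lesssim(Mu)^\theta\,M\big[(M(w_1+w_2))^{2-\theta}\big].\]
By H\"older's inequality and the maximal theorem, the integral of the right hand side is $\lesssim\norm u_{L^2}^\theta\norm{w_1+w_2}_{L^2}^{2-\theta}\lesssim\E^{\theta/4}\E^{1-\theta/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:core}]
At every point and scale,
\[|\chi_t*Q\omega_i|\le\min_j|\chi_t*Q\omega_j|+|\chi_t*(Q\omega_1-Q\omega_2)|.\]
Claims \ref{cl:small} and \ref{cl:large} thus give $\norm{Q\omega_i}_{\H^1}\lesssim\E^{1-\theta/4}$. By Claim \ref{cl:majorant}, $\E\lesssim\E^{1-\theta/4}$, and so $\E\lesssim1$.
\end{proof}

\subsection{Passage to $\R^n$}
\begin{proof}[Proof of Theorem \ref{t:stable}]
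Let $\epsilon_n=1/(4C_0C_1)$, with $C_1$ from (F4). The case $f=0$ is trivial. The hypotheses on $G$ are invariant under $G\mapsto\lambda^{-2}G(\lambda\,\cdot)$, so we may assume that $\norm f_{\H^1}=1/(2C_1)$.

For $k\in\mathbb N$, choose $L_k\ge k$ so that $\psi_1,\dots,\psi_k$ are supported in $I_k=(-L_k/2,L_k/2)^n$. Let $\K$ consist of the $L_k$-periodisations of those $h\in\operatorname{span}\{\psi_1,\dots,\psi_k\}$ with $\norm h_{\H^1}\le1$. Let $\pi$ be the radial retraction of $L^2(\R^n)^2$ onto the ball $\norm z^2\le2C_0$. Given $\omega_1,\omega_2\in L^2(\T_{L_k})$, let $F(\omega_1,\omega_2)$ be the periodisation of
\[\Pi_k\big(f-G(\pi z)\big),\qquad\text{where }z=1_{I_k}(\omega_1+\omega_2,\omega_1-\omega_2).\]
By the choice of $\epsilon_n$, the map $F$ takes values in $\K$. It is continuous since $\psi_j\in\mathrm{CMO}$.

Proposition \ref{p:core}, with $\eta$ small enough, gives $\omega_1^k,\omega_2^k\ge0$ such that the corresponding $z_k$ satisfies $\norm{z_k}^2\le2C_0$. Hence $\pi z_k=z_k$, and
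\[\Big|\int_{\R^n}\psi_j\big(Q\omega_1^k-Q\omega_2^k+G(z_k)-f\big)\Big|\le\frac1k\qquad\text{for }j\le k.\]
Along a subsequence, $1_{I_k}\omega_i^k\rightharpoonup\omega_i\ge0$ in $L^2(\R^n)$. Put $\omega=\omega_1+\omega_2$ and $\gamma=\omega_1-\omega_2$. Then $|\gamma|\le\omega$ and $\norm\omega_{L^2}^2\le2C_0=4C_0C_1\norm f_{\H^1}$.

By Lemma \ref{l:limit}, the identity \eqref{e:polar} and the weak continuity of $G$, the function $\tilde Q(\omega,\gamma)+G(\omega,\gamma)-f$ is orthogonal to every $\psi_j$. It belongs to $\H^1(\R^n)$ by Lemma \ref{l:upper}, so it vanishes by (F4).
\end{proof}

\section{The equation with $L^p$ data}
When $p>1$, the positive and negative parts of $f$ can be treated separately.

\begin{proof}[Proof of Theorem \ref{t:Lp}]
Let $f\ge0$, $q=2p$, $k\ge\max\{4,q\}$ and $I_k=(-k/2,k/2)^n$. Let $f_k$ be the $k$-periodisation of $1_{I_k}\min\{f,k\}$. After a dilation, Lemma \ref{l:damped} gives $0\le\omega_k\in L^4(\T_k)$ with
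\[Q\omega_k=f_k-\omega_k^2/k.\]
In particular, $|R\omega_k|^2\le(1+1/k)\omega_k^2$ and $Q\omega_k\le f_k\le k$. The estimate \eqref{e:Lq} is dilation invariant, and $q^2/(4(q-2))=pp'/2$. Therefore
\[\Big(1-\frac q{4k}\Big)\norm{\omega_k}_{L^q(I_k)}^2\le\frac{pp'}2\norm f_{L^p}.\]
Along a subsequence, $1_{I_k}\omega_k\rightharpoonup\omega\ge0$ in $L^q(\R^n)$. Since $Q\omega_k\to f$ in $L^1_{loc}$, Lemma \ref{l:limit} gives $Q\omega=f$. This proves (i).

For (ii), apply (i) to $f^+$ and $f^-$ and use \eqref{e:polar}.
\end{proof}

\section{The proof of Theorem \ref{t:square}}
The obstruction comes from the maximum principle. We use the stationary case of a theorem of Silvestre~\cite[Theorem 1.1]{Sil12}.

\begin{theorem}\label{t:Silvestre}
There exists $\alpha=\alpha(n)\in(0,1)$ with the following property. If $v$ is smooth and bounded, $|V|\le1$ and $\Lambda v+V\cdot\nabla v=h$ in $\R^n$, then $\norm v_{C^\alpha}\lesssim\norm v_{L^\infty}+\norm h_{L^\infty}$.
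\end{theorem}

Let $B=B(0,1/2)$ and
\[f(x)=-\frac{1_B(x)}{|x|^n\log^3(1/|x|)}+c\,1_{B(0,1)\setminus B}(x),\]
where $c>0$ is chosen so that $\int f=0$. By (F2), $f\in\H^1(\R^n)$. Suppose that $Q\omega=f$ for some $\omega\in L^2(\R^n)$. Below, $C$ may depend on $\omega$.

We have $|\omega|\le|R\omega|+(f^+)^{1/2}$ a.e., and $|\omega|<|R\omega|$ a.e.\ in $B$. Hence we may write
\[\omega=V\cdot R\omega+g,\qquad|V|\le1,\quad|g|\le(f^+)^{1/2},\quad|V|<1\text{ a.e.\ in }B.\]
We cut off and mollify $(1-1/k)V$ and $g$. This gives $V_k,g_k\in C_c^\infty$ with $|V_k|\le1-1/k$, $|g_k|\le C$, $V_k\to V$ in $L^1_{loc}$ and
\[\norm{(V_k-V)\cdot R\omega}_{L^2}+\norm{g_k-g}_{L^2}\le C/k.\]
Let $\omega_k\in L^2$ solve $\omega_k=V_k\cdot R\omega_k+g_k$. Since $\norm{V_k}_{L^\infty}<1$, the solution exists, and difference quotients show that $\omega_k\in W^{m,2}$ for all $m$.

\begin{claim}\label{cl:weak}
$\omega_k\rightharpoonup\omega$ in $L^2(\R^n)$.
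\end{claim}

\begin{proof}
The difference $z_k=\omega_k-\omega$ satisfies $\norm{z_k-V_k\cdot Rz_k}_{L^2}\le C/k$. Thus $\norm{z_k}_{L^2}\le C$, and every weak limit point $z$ solves $z=V\cdot Rz$. Since $\norm{Rz}_{L^2}=\norm z_{L^2}$, both $Rz$ and $z$ vanish a.e.\ in $B$.

Their Poisson integrals therefore extend harmonically across $B$ by odd reflection. By \eqref{e:CR}, both $P_tz$ and $\partial_tP_tz$ vanish on $B\times\{0\}$. Analyticity gives $z=0$.
\end{proof}

\begin{claim}\label{cl:growth}
$|P_t\Omega|\le Ct^{\alpha-1}$ for $0<t\le1$.
\end{claim}

\begin{proof}
The function $v_k=\int_0^1P_t\omega_k\,dt$ is smooth and vanishes at infinity. By \eqref{e:CR}, $(\Lambda v_k,-\nabla v_k)=\Omega_k-P_1\Omega_k$. Hence
\[\Lambda v_k+V_k\cdot\nabla v_k=g_k-P_1\omega_k+V_k\cdot P_1R\omega_k.\]
By Claim \ref{cl:weak}, the right hand side and $P_1v_k$ are bounded uniformly in $k$. At a maximum point $x$ of $v_k$ we have $\nabla v_k(x)=0$, and so
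\[C\ge\Lambda v_k(x)=c_n\int_{\R^n}\frac{v_k(x)-v_k(y)}{|x-y|^{n+1}}\,dy\ge v_k(x)-P_1v_k(x).\]
The same argument applies to $-v_k$, so $\norm{v_k}_{L^\infty}\le C$. Theorem \ref{t:Silvestre} gives $\norm{v_k}_{C^\alpha}\le C$. It follows that
\[|P_t\Omega_k-P_{t+1}\Omega_k|=|\nabla_{x,t}P_tv_k|\le Ct^{\alpha-1}.\]
Since $|P_{t+1}\Omega_k|\le C$, the claim follows on letting $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:square}]
By \eqref{e:box}, Claim \ref{cl:growth} and the Cauchy--Schwarz inequality, for small $r>0$ we have
\[r^n|\chi_r*f(0)|\le\frac Cr\int_0^rt^{\alpha-1}\int_{B(0,r)}|P_t\Omega|\,dx\,dt\le Cr^{\alpha+n/2-1}\le Cr^\alpha.\]
However, $\chi\ge0$ and $\chi(0)>0$, so the definition of $f$ gives $r^n|\chi_r*f(0)|\gtrsim\log^{-2}(1/r)$. This is a contradiction as $r\to0$.
\end{proof}

\end{document}
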